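\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\on}{\operatorname}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}

\title[Small points over higher-dimensional bases]{The Lang--Silverman and torsion conjectures over higher-dimensional bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study rational points of an abelian variety $A$ over the function field of a complex projective manifold $X$ of any dimension. Assume that $A$ has maximal variation or that $X$ is not uniruled. We prove that the Faltings height of $A$, viewed as a divisor class on $X$, is bounded in terms of the canonical class of $X$ and the N\'eron--Tate height of any point that has no small multiple in a proper abelian subvariety. The constants depend only on $\dim A$. As an application, we bound the torsion of a traceless abelian variety in terms of its dimension alone when $X$ dominates no positive-dimensional variety of general type. We also bound the torsion of a simple abelian variety of maximal variation in terms of its dimension and the canonical volume of $X$.
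\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Overview}
Given an abelian variety $A$ over a global field, two classical conjectures say that its rational points cannot be too small. The torsion conjecture predicts a uniform bound for the order of a torsion point. The Lang--Silverman conjecture predicts that a point generating a dense subgroup has N\'eron--Tate height at least a fixed multiple of the Faltings height of $A$.

Both conjectures are now known over the function field of a complex curve. The height bound for elliptic curves is proved in \cite{HS}. Full level structures are bounded in \cite{Nadel} and \cite{HT}, and torsion points of abelian varieties with real multiplication are bounded in \cite{BT}. The general case is a recent theorem of Looper and Yap \cite{LY}, with constants depending on $\dim A$ and on the gonality of the curve. A second proof is given by Gao and Gu \cite{GG}.

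Much less is known over the function field of a variety $X$ of higher dimension. One can restrict $A$ to a curve in $X$, but the resulting constants depend on the curve. For instance, a very general abelian variety $X$ of large dimension has trivial canonical class, while all of its curves have large gonality. Memariansorkhabi \cite{Mem} raised the problem of finding a higher-dimensional form of the torsion conjecture. For abelian varieties with real multiplication, he bounded the torsion in terms of the canonical volume of the base. For full level structures, the corresponding results are due to Abramovich and V\'arilly-Alvarado \cite{AV} and to Brunebarbe \cite{Bru1}, \cite{Bru2}. They rely on the ramification of the full level cover along the entire boundary of the moduli space. A single torsion point does not provide this ramification.

In this paper we treat arbitrary abelian varieties over bases of arbitrary dimension. We prove one inequality between divisor classes on $X$, which applies both to torsion points and to points of infinite order.

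\subsection{Set-up}\label{sec:setup}
Let $X$ be a smooth connected complex projective variety of dimension $n\geq 1$, and let $K=\C(X)$. Let $A$ be an abelian variety over $K$ of dimension $g\geq 1$, let $L$ be a polarization of $A$ defined over $K$, and let $P\in A(K)$. We write $\chi(L)=(L^g)/g!$. Abelian subvarieties are defined over $K$ unless we say otherwise.

The triple $(A,L,P)$ extends to a polarized abelian scheme with a section over a dense Zariski open set $U\subset X$. Locally on $U$, it is described by a holomorphic period matrix $\tau$ in the Siegel upper half space $\mathbb H_g$ and a holomorphic lift $z\in\C^g$ of $P$. Put $Y=\on{Im}\tau$, $y=\on{Im}z$ and $dd^c=\frac{i}{2\pi}\partial\bar\partial$. The Hodge form and the Betti form are
\[
\omega_A=-dd^c\log\det Y,\qquad \beta_P=2\pi\, dd^c\left(y^tY^{-1}y\right).
\]
They are well-defined closed semipositive $(1,1)$-forms on $U$ with the following standard properties (see \cite{CGHX} for the Betti form).
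\begin{itemize}
\item The form $\omega_A$ depends only on the isogeny class of $A$, and it is additive in products.
\item We have $\beta_{jP}=j^2\beta_P$. In particular, $\beta_P=0$ if $P$ is torsion.
\item If $f:A\to A'$ has finite kernel and $f^*L'=L$, then $\beta_{f(P)}=\beta_P$.
\end{itemize}
The extensions by zero of $\omega_A$ and $\beta_P$ are closed positive currents on $X$ (see Remark \ref{rmk-mass}). We denote their classes by
\[
h(A),\ \hat h_L(P)\in H^{1,1}(X,\R).
\]
If $H$ is an ample class on $X$, then $h(A)\cdot H^{n-1}$ and $\hat h_L(P)\cdot H^{n-1}$ are the stable Faltings height and the N\'eron--Tate height with respect to $H$; see \cite{FC} and \cite{GV}. This interpretation is not used in the proofs.

For two classes in $H^{1,1}(X,\R)$, we write $\alpha\leq\alpha'$ if $\alpha'-\alpha$ is pseudo-effective, that is, if it contains a closed positive current. Let $S_A$ be the reduced divisor of bad reduction of $A$. Its components are the prime divisors of $X$ around which the monodromy on the first homology of the fibers is nontrivial.

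We say that $A$ has \emph{maximal variation} if the period map has rank $n$ at a general point. We say that $A$ is \emph{traceless} if it receives no nonzero $K$-homomorphism from a constant abelian variety.

\begin{defn}
The point $P$ is \emph{$N$-free} if none of $P,2P,\ldots,NP$ lies in an abelian subvariety $B\neq A$.
\end{defn}

If $\Z P$ is Zariski dense, then $P$ is $N$-free for every $N$. If $A$ is simple, then every point of order greater than $N$ is $N$-free.

\subsection{Main results}
Our height inequality is the following.

\begin{theorem}\label{thm-height}
For every $g\geq 1$ and $\eps>0$, there are constants $N$ and $C$, depending only on $g$ and $\eps$, with the following property. Suppose that $A$ has maximal variation or that $X$ is not uniruled. If $P$ is $N$-free, then
\[
\left(\frac 2g-\eps\right)h(A)\ \leq\ K_X+C\,\hat h_L(P).
\]
\end{theorem}

\begin{remark}
The constants are effective. They do not depend on $X$, on its dimension, or on the degree of $L$, and there is no semistability assumption. If $K_X$ is numerically trivial and $\Z P$ is Zariski dense, we obtain the Lang--Silverman inequality
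\[
\hat h_L(P)\geq c(g)\,h(A),\qquad c(g)>0,
\]
as an inequality of classes. Thus it holds for all polarizations of $X$ at once. For $g=1$, the coefficient $2/g$ is optimal and $\eps$ cannot be removed; see Example \ref{example-modular}.
\end{remark}

The Arakelov inequality bounds $\frac2g h(A)$ by $K_X+S_A$. Therefore, the main point is to control the bad reduction. This does not require any hypothesis on $X$ or on the variation of $A$.

\begin{theorem}\label{thm-conductor}
For every $g\geq 1$ and $\eps>0$, there are constants $N$ and $C$, depending only on $g$ and $\eps$, such that
\[
S_A\ \leq\ \eps\, h(A)+C\,\hat h_L(P)
\]
whenever $P$ is $N$-free.
\end{theorem}

For torsion points, we obtain the following.

\begin{theorem}\label{thm-torsion}
For every $g\geq1$ there is an integer $N(g)$ with the following property. Suppose that $A(K)$ contains a torsion point of order greater than $N(g)$.
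\begin{enumerate}
\item If $A$ is traceless, then $X$ admits a dominant rational map to a variety of general type of positive dimension.
\item If every nonzero abelian subvariety of $A$ has maximal variation, then $X$ is of general type.
\end{enumerate}
\end{theorem}

A variety that is special in the sense of Campana admits no map as in (1). This applies to every variety of Kodaira dimension zero \cite{Campana}. Over such bases, the torsion of a traceless abelian variety is therefore bounded in terms of $g$ alone. For an arbitrary base, let
\[
\on{vol}(X)=\limsup_{k\to\infty}\frac{n!\,h^0(X,kK_X)}{k^n}
\]
be the canonical volume. The next result solves the problem of \cite{Mem} without any assumption on endomorphisms.

\begin{theorem}\label{thm-volume}
For every $g\geq 1$ and $V\geq 0$ there is a constant $N(g,V)$ with the following property. If $\on{vol}(X)\leq V$ and every nonzero abelian subvariety of $A$ has maximal variation, then
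\[
|A(K)_{\on{tors}}|\leq N(g,V).
\]
\end{theorem}

The hypothesis holds when $A$ is simple and has maximal variation. It is not enough to assume that $A$ is traceless and has maximal variation; see Example \ref{example-product}.

\begin{remark}
For $n=1$, Theorem \ref{thm-torsion} and Theorem \ref{thm-volume} are contained in \cite{LY}. For $n>1$, restricting to a complete intersection curve $\Gamma$ replaces $K_X\cdot\Gamma$ by the larger number $\deg K_\Gamma$, so it does not give Theorem \ref{thm-height}. We construct a positive current on $X$ itself.
\end{remark}

The potential of this current is the sum of two functions. The first is the mean of the logarithmic norm of Riemann's theta function, which is studied in \cite{Autissier} and \cite{dJS}. It has a large logarithmic pole along a divisor where the monodromy pairing is large. The second is the logarithmic norm of a determinant of theta functions evaluated at multiples of $P$. It has a large logarithmic pole along the remaining divisors of bad reduction.

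Several of these ideas come from earlier work. The distinction between large and small component groups is due to Hindry and Silverman \cite{HS}. Theta functions and zero estimates are applied to the Lang--Silverman conjecture by David \cite{David}. Evaluation determinants are the main tool of \cite{LY}, in the form of the Arakelov--Green functions of \cite{Looper}. That paper also estimates them at places of potentially good reduction, and uses Zarhin's trick and Weil restriction. The idea of correcting the Siegel metric by a function that vanishes at the boundary appears in \cite{Nadel} and \cite{Bru1}.

\section{Principal polarizations}\label{sec:principal}

This section contains the local analysis for principally polarized families. We fix an integer $\kappa\geq 1$ and put
\[
m=64\kappa^2,\qquad M=m^g.
\]

Let $A=\C^g/(\Z^g+\tau\Z^g)$ be a principally polarized complex abelian variety. For $l\geq 1$ and $a\in\frac1l\Z^g/\Z^g$, we set
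\begin{align*}
\theta_{l,a}(z,\tau)&=\sum_{\nu\in a+\Z^g}\exp\left(\pi i l\,\nu^t\tau\nu+2\pi i l\,\nu^tz\right),\\
\|\theta_{l,a}\|(z)&=(\det Y)^{1/4}\,e^{-\pi l\,y^tY^{-1}y}\,|\theta_{l,a}(z,\tau)|.
\end{align*}
The function $\theta_{1,0}$ is a section of a symmetric line bundle $L$ representing the polarization. The $\theta_{l,a}$ form an orthogonal basis of $H^0(A,L^l)$, and the mean of $\|\theta_{l,a}\|^2$ over $A$ is $(2l)^{-g/2}$. If we write $z=\alpha+\tau b$ with $\alpha,b\in\R^g$, the triangle inequality gives
\begin{align}\label{theta-bound}
\|\theta_{l,a}\|(z)\leq(\det Y)^{1/4}\sum_{x\in a+b+\Z^g}e^{-\pi l\,x^tYx}.
\end{align}

Let $P\in A$ be represented by $z$, and let $J=(j_1,\ldots,j_M)\in\Z^M$. We define
\begin{align*}
I&=\int_{[0,1]^{2g}}\log\|\theta_{1,0}\|^2(\alpha+\tau b)\,d\alpha\,db,\\
F_J&=\frac1M\log\left|\det\big(\theta_{m,a}(j_iz,\tau)\big)_{i,a}\right|^2+\frac12\log\det Y-\frac{2\pi m}{M}\sum_{i=1}^M j_i^2\,y^tY^{-1}y,\\
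\Psi_J&=I+F_J.
\end{align*}

These quantities do not depend on the symplectic basis or on the lift $z$. Indeed, a change of basis replaces $L$ by its translate by a point of order dividing $2$. This does not affect $I$. Since $m$ is even, it does not change $L^m$. A metric on $L^m$ with invariant curvature is unique up to a scalar. Up to an additive constant depending only on $g$ and $m$, the number $\frac M2F_J$ is the logarithm of the norm of $\det(s_a(j_iP))$, where $(s_a)$ is any orthonormal basis of $H^0(A,L^m)$. This norm is independent of the scalar.

\begin{lemma}\label{lemma-curvature}
Consider a holomorphic family $(A,L,P)$ over a connected complex manifold, with $L$ principal. Assume that $F_J$ is not identically $-\infty$. Then $\Psi_J$ is locally the sum of a plurisubharmonic function and a smooth function, and
\[
dd^c\Psi_J\geq-\omega_A-m\big(\max_i j_i^2\big)\beta_P.
\]
\end{lemma}

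\begin{proof}
The determinant in $F_J$ is holomorphic, and it does not vanish on any open set because the base is connected. Hence
\[
dd^cF_J\geq-\tfrac12\omega_A-m\big(\max_ij_i^2\big)\beta_P.
\]
For the other term, we have
\[
I=\frac12\log\det Y+\int_{[0,1]^{2g}}\log\left|e^{\pi i\,b^t\tau b}\,\theta_{1,0}(\alpha+\tau b,\tau)\right|^2d\alpha\,db.
\]
For fixed $(\alpha,b)$, the integrand is plurisubharmonic in $\tau$. It is locally bounded above, uniformly in $(\alpha,b)$. The integral is finite, so it is plurisubharmonic. Therefore $dd^cI\geq-\frac12\omega_A$.
\end{proof}

We now describe the boundary behavior. Let $\D$ be the unit disc, and let $(u,w)$ be coordinates on $\D\times\D^{n-1}$. A family $(A,L,P)$ over $\{u\neq0\}$ is in \emph{normal form of toric rank $r$} if
\begin{align}\label{normal-form}
\tau=\frac{\log u}{2\pi i}\begin{pmatrix}Q&0\\0&0\end{pmatrix}+\tau_0(u,w),\qquad
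z=\frac{\log u}{2\pi i}\begin{pmatrix}v\\0\end{pmatrix}+z_0(u,w),
\end{align}
where
\begin{itemize}
\item $Q$ is a positive definite symmetric integral $r\times r$ matrix and $v\in\Z^r$;
\item $\tau_0$ and $z_0$ are holomorphic on $\D^n$;
\item the lower right block of $\on{Im}\tau_0$, of size $g-r$, is positive definite on $\D^n$.
\end{itemize}
A general point of a divisor always means a point outside a proper Zariski closed subset. Estimates near $u=0$ are understood to hold uniformly on a smaller polydisc.

\begin{lemma}\label{lemma-normal-form}
Let $(A,L,P)$ be defined over the function field of a normal complex variety, with $L$ principal. If $A$ has semistable reduction along a prime divisor $E$, then the family is in normal form near a general point of $E$.
\end{lemma}

\begin{proof}
The statement for $\tau$ is standard. The local monodromy $\mu$ satisfies $(\mu-1)^2=0$. The saturation of the image of $\mu-1$ is isotropic, so it is spanned by the first $r$ vectors of a symplectic basis. The nilpotent orbit theorem \cite{Schmid} then gives the formula for $\tau$; see also \cite[Chapters III--IV]{FC}.

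Near a general point of $E$, the identity component of the N\'eron model is a semi-abelian scheme, and $z$ is a system of linear coordinates on its Lie algebra. The component group is finite, so some multiple $kP$ with $k\geq1$ extends to a section of this scheme. Let $z_1$ be a local holomorphic logarithm of this section. Then $kz=z_1+p_1+\tau p_2$ with $p_1,p_2\in\Z^g$. This gives the formula for $z$ with $v\in\mathbb Q^r$. Since $P$ is single-valued, the real vector $(v,0)$ is a period. Hence $v\in\Z^r$.
\end{proof}

\subsection{Fibers with a toric part}

\begin{lemma}\label{lemma-toric}
If the family is in normal form of toric rank $r\geq 1$, then
\[
\Psi_J\leq\kappa\log|u|+O(1).
\]
\end{lemma}

\begin{proof}
Put $\rho=-\frac1{2\pi}\log|u|$. For $x\in\R^g$, let $x'\in\R^r$ be the vector of its first $r$ coordinates. By (\ref{normal-form}), there are $c_1,c_2>0$ such that
\begin{align}\label{Y-bound}
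x^tYx\geq(\rho-c_1)\,x'^tQx'+c_2|x|^2
\end{align}
for all $x$. We may assume that $\rho\geq c_1+2$.

Let $\delta(x')$ be the distance from $x'$ to $\Z^r$ in the Euclidean metric defined by $Q$. The function $\delta$ is bounded and Lipschitz, and $\det Y=O(\rho^g)$. So (\ref{theta-bound}) and (\ref{Y-bound}) give
\begin{align}\label{tropical-bound}
\log\|\theta_{l,a}\|^2(\alpha+\tau b)\leq l\,\delta(a'+b')^2\log|u|+O(\log\rho),
\end{align}
uniformly in $\alpha$ and $b$. Choose a nonzero $\ell\in\Z^r$ for which $q=\ell^tQ\ell$ is minimal.

We first estimate $I$. The open balls of radius $\sqrt q/2$ around the points of $\Z^r$ are disjoint. Hence, for $0\leq s\leq\sqrt q/2$, the subset $\{\delta\leq s\}$ of $\R^r/\Z^r$ has measure at most $(2s/\sqrt q)^r\leq 2s/\sqrt q$. It follows that
\[
\int_{\R^r/\Z^r}\delta^2\geq\int_0^{\sqrt q/2}2s\left(1-\frac{2s}{\sqrt q}\right)ds=\frac q{12}.
\]
Since $\log|u|<0$, integration of (\ref{tropical-bound}) gives
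\begin{align}\label{I-bound}
I\leq\frac q{12}\log|u|+O(\log\rho).
\end{align}

Next we estimate $F_J$. Let $b=Y^{-1}y$ be the coordinate of $P$, and put $\xi=b-(Q^{-1}v,0)$. By (\ref{normal-form}), we have $Y\xi=O(1)$. By (\ref{Y-bound}), this implies $\xi=O(1)$. The first $r$ rows of $Y\xi=O(1)$ then give $\rho\,Q\xi'=O(1)$. Thus
\[
b'=Q^{-1}v+O(1/\rho).
\]
Write $\langle\cdot\rangle$ for the distance to the nearest integer. For $j\in\Z$ and $x'\in a'+jQ^{-1}v+\Z^r$, we have $\ell^tQx'\equiv\ell^tQa'$ modulo $\Z$. By the Cauchy--Schwarz inequality, $x'^tQx'\geq\langle\ell^tQa'\rangle^2/q$. Therefore (\ref{tropical-bound}) gives
\[
\log\|\theta_{m,a}\|^2(j_iz)\leq\frac mq\,\langle\ell^tQa'\rangle^2\log|u|+O(\log\rho)
\]
for all $i$ and $a$. The leading term does not depend on $i$. Expanding the determinant, we obtain
\begin{align}\label{F-bound}
F_J\leq\frac mq\left(\frac1M\sum_a\langle\ell^tQa'\rangle^2\right)\log|u|+O(\log\rho).
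\end{align}

There are two cases.
\begin{itemize}
\item Suppose that $q\geq m$. Then $q/12>\kappa$, and (\ref{F-bound}) gives $F_J\leq O(\log\rho)$.
\item Suppose that $q<m$. The character $a\mapsto\exp(2\pi i\,\ell^tQa')$ of $\frac1m\Z^g/\Z^g$ is nontrivial, as one sees by taking $a'=\ell/m$. Since $\langle s\rangle^2\geq(1-\cos2\pi s)/(2\pi^2)$, the average in (\ref{F-bound}) is at least $1/(2\pi^2)>1/20$. Moreover,
\[
\frac q{12}+\frac m{20q}\geq\sqrt{\frac m{60}}>\kappa.
\]
\end{itemize}
In both cases, the sum of (\ref{I-bound}) and (\ref{F-bound}) has leading coefficient strictly greater than $\kappa$. This absorbs the term $O(\log\rho)$.
\end{proof}

\begin{remark}\label{rmk-mass}
In normal form, $-\log\det Y$ and $y^tY^{-1}y$ are single-valued plurisubharmonic functions on $\{u\neq0\}$. The first is bounded above. The second equals $b^ty=O(\rho)$, so it is bounded above after adding a multiple of $\log|u|$. Hence $\omega_A$ and $\beta_P$ have finite mass near $u=0$.

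Over a finite extension of $K$, every polarized abelian variety admits an isogeny, compatible with the polarizations, to a principally polarized one with semistable reduction. So in the setting of Section \ref{sec:setup}, both forms have locally finite mass outside a subset of codimension at least two in $X$. By the extension theorems of Skoda--El Mir \cite[Chapter III]{Demailly} and Harvey \cite{Harvey}, their extensions by zero are closed positive currents.
\end{remark}

\subsection{Fibers without a toric part}
If $r=0$, the family and the section extend over $u=0$, and $\Psi_J$ is bounded above. We need a better estimate when $P$ specializes into a proper subgroup.

\begin{lemma}\label{lemma-no-toric}
Let the family be in normal form of toric rank $0$, and let $1\leq d\leq\kappa$. Suppose that for every $w$, the point $P(0,w)$ lies in a closed algebraic subgroup $G$ of its fiber, of codimension $c\geq1$, with
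\[
h^0(G,L^m)\leq 4^c\,d\,m^{g-c}.
\]
Then $\Psi_J\leq\kappa\log|u|+O(1)$.
\end{lemma}

\begin{proof}
The function $I$ is bounded above, and the last two terms in the definition of $F_J$ are bounded. So it suffices to prove, for each fixed $w$, that the determinant in $F_J$ vanishes at $u=0$ to order at least $\kappa M/2$.

Let $\mathcal A\to\D$ be the family obtained by fixing $w$. Let $\mathcal L$ be the line bundle on $\mathcal A$ of which the $\theta_{m,a}$ are sections, and let $\mathcal I$ be the ideal sheaf of $G$ in $\mathcal A$. The normal bundle of $G$ in the central fiber is trivial, and so is the normal bundle of the central fiber in $\mathcal A$. Hence $\mathcal I^i/\mathcal I^{i+1}=\on{Sym}^i(\mathcal I/\mathcal I^2)$ is a successive extension of $\binom{i+c}{c}\leq(i+1)^c$ copies of $\mathcal O_G$. Summing over $0\leq i<\kappa$, we find
\begin{align}\label{jet-count}
h^0(\mathcal L/\mathcal I^\kappa\mathcal L)\leq\kappa^{c+1}\,4^c\,d\,m^{g-c}=\kappa M\,\frac{d}{(16\kappa)^c}\leq\frac{\kappa M}2.
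\end{align}

Let $R=\C\{u\}$. The matrix in $F_J$ represents the evaluation map
\[
\on{ev}:\bigoplus_aR\,\theta_{m,a}\longrightarrow\bigoplus_{i=1}^M\big((j_iP)^*\mathcal L\big)_0\cong R^M.
\]
The order of its determinant is the length of its cokernel, with both infinite if the determinant is zero. Each section $j_iP$ passes through $G$ at $u=0$, so it pulls $\mathcal I$ back into the ideal $(u)$. Therefore $\on{ev}$ modulo $u^\kappa$ factors through $H^0(\mathcal L/\mathcal I^\kappa\mathcal L)$. The module $(R/u^\kappa)^M$ has length $\kappa M$. By (\ref{jet-count}), the cokernel of $\on{ev}$ has length at least $\kappa M/2$.
\end{proof}

\section{Arbitrary polarizations}\label{sec:arbitrary}

We now prove Theorem \ref{thm-conductor}. We first allow the constants to depend on $\chi(L)$, and then remove this dependence.

We begin with three lemmas about an abelian variety $A$ of dimension $g$ over an algebraically closed field of characteristic zero. For an ample class $L$ and a subvariety $W$, we write $\deg_LW=(L^{\dim W}\cdot W)$.

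\begin{lemma}\label{lemma-bezout}
Let $Z\subset A$ be the intersection of any collection of effective divisors that are numerically equivalent to an ample class $L$. Then the sum of the $L$-degrees of the irreducible components of $Z$ is at most $(L^g)$.
\end{lemma}

\begin{proof}
Start with the list of subvarieties consisting of $A$ alone. If a member $W$ of the list is not contained in $Z$, choose a divisor $D$ in the collection that does not contain $W$, and replace $W$ by the components of $W\cap D$. The members of the new list still cover $Z$, and their total degree has not increased. Since dimensions drop, the process stops. At that point, every component of $Z$ is in the list.
\end{proof}

\begin{defn}
Let $T\geq1$. A point $P$ of a polarized abelian variety $(A,L)$ is \emph{$T$-generic} if none of $P,2P,\ldots,TP$ lies in an abelian subvariety $B\neq A$ with $\deg_LB\leq T$. Over a field that is not algebraically closed, this condition refers to the algebraic closure.
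\end{defn}

The next lemma is a simple case of the zero estimate of Philippon \cite{Philippon}. We include the usual proof.

\begin{lemma}\label{lemma-zero}
Let $T=g!\,\chi(L)\,m^g$, and let $P$ be $T$-generic. Then no effective divisor numerically equivalent to $mL$ contains all of the points $jP$ with $0\leq j\leq gT$.
\end{lemma}

\begin{proof}
Suppose that $D$ is such a divisor. For $0\leq k\leq g$, put
\[
V_k=\bigcap_{j=0}^{kT}(D-jP).
\]
These sets decrease, they contain $0$, and $\dim V_0=g-1$. So $\dim V_k=\dim V_{k+1}$ for some $k<g$. Let $W$ be a component of $V_{k+1}$ of this dimension. The set
\[
Z=\{x\in A: W+x\subset V_k\}=\bigcap_{w\in W}(V_k-w)
\]
is an intersection of translates of $D$, and it contains $jP$ for $0\leq j\leq T$.

For $x\in Z$, the translate $W+x$ is one of the finitely many components of $V_k$. Hence $Z$ is a finite union of cosets of the identity component $B$ of the stabilizer of $W$. We have $B\neq A$. By Lemma \ref{lemma-bezout} for the class $mL$, there are at most $T$ such cosets, and $\deg_LB\leq T$. Two of the points $0,P,\ldots,TP$ therefore lie in the same coset. This contradicts the assumption on $P$.
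\end{proof}

\begin{lemma}\label{lemma-fixed}
Let $\sigma\neq1$ be an automorphism of $(A,L)$, and let $d=\chi(L)$. Let $G=\ker(1-\sigma)$, and let $c\geq1$ be its codimension. Then $G$ has at most $4^c$ components, its identity component has degree at most $g!\,4^cd$, and
\[
h^0(G,L^m)\leq4^c\,d\,m^{g-c}.
\]
\end{lemma}

\begin{proof}
Let $B$ be the identity component of $G$, and let $B'=(1-\sigma)A$. The automorphism $\sigma$ has finite order and preserves $L$. So $B$ and $B'$ are orthogonal for $L$, and the sum map $B\times B'\to A$ is an isogeny of degree $|B\cap B'|$. Hence
\[
\chi(L|_B)\leq\chi(L|_B)\,\chi(L|_{B'})=d\,|B\cap B'|.
\]
Since $G=B+(G\cap B')$, the number of components of $G$ is $|G\cap B'|/|B\cap B'|$. Finally, $|G\cap B'|$ is the degree of $1-\sigma$ on $B'$. It is a product of $2c$ numbers of the form $|1-\zeta|$ with $|\zeta|=1$, so it is at most $4^c$. Each component of $G$ contributes $m^{g-c}\chi(L|_B)$ to $h^0(G,L^m)$, and the three bounds follow.
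\end{proof}

\subsection{Polarizations with bounded degree}
We return to the setting of Section \ref{sec:setup}. For $g,d\geq1$ and $0<\eps\leq1$, we put
\begin{align}\label{constants}
\kappa=\left\lceil\frac{2(3d)^{2g}}{\eps}\right\rceil,\qquad m=64\kappa^2,\qquad T=T(g,d,\eps)=g!\,d\,m^g.
\end{align}

\begin{proposition}\label{prop-bounded}
If $\chi(L)=d$ and $P$ is $T(g,d,\eps)$-generic, then
\[
S_A\leq\eps\,h(A)+mg^2T^2\,\hat h_L(P).
\]
\end{proposition}

\begin{proof}
Let $K'=K(A[3d])$, and let $X'$ be the normalization of $X$ in $K'$. The preimage $U'$ of $U$ is a connected finite \'etale Galois cover of $U$. The kernel of the polarization is contained in $A[d]$. Dividing by a maximal isotropic subgroup of this kernel, we obtain an isogeny over $U'$,
\[
f:(A,L)\to(A_1,L_1),\qquad f^*L_1=L,
\]
where $L_1$ is principal. Let $P_1=f(P)$.

Since $m$ is even, the line bundles $L_1^m$ of Section \ref{sec:principal} form an algebraic line bundle on $A_1$. It is a power of the pullback of the Poincar\'e bundle by the graph of the polarization. Evaluation at the sections $jP_1$, for $0\leq j\leq gT$, is thus a morphism of algebraic vector bundles on $U'$ whose source has rank $M=m^g$. It is injective at the generic point, by Lemma \ref{lemma-zero} applied to pullbacks of divisors under $f$. So we can choose $J\in\{0,\ldots,gT\}^M$ such that the function $F_J$ of $(A_1,L_1,P_1)$ is not identically $-\infty$.

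Let $\Psi$ be the average of $\Psi_J$ over the Galois group of $U'\to U$. It is a function on $U$. By Lemma \ref{lemma-curvature},
\begin{align}\label{global-curvature}
dd^c\Psi\geq-\omega_A-mg^2T^2\beta_P.
\end{align}

Let $E\subset X\setminus U$ be a prime divisor with local equation $t$ and local monodromy $\mu$. Near a point of $X'$ over a general point of $E$, there are coordinates $(u,w)$ with $t=u^e$. Here $e$ is the order of $\mu$ modulo $3d$. By the Cayley--Hamilton theorem, the ring $(\Z/3d)[\mu]$ has at most $(3d)^{2g}$ elements, so $e\leq(3d)^{2g}$. The matrix $\mu^e$ is quasi-unipotent and congruent to $1$ modulo $3$, hence unipotent. Thus $A$ and $A_1$ are semistable along $u=0$, and Lemma \ref{lemma-normal-form} applies to $A_1$. There are three possibilities.
\begin{itemize}
\item If $\mu=1$, the toric rank is $0$ and $\Psi_J$ is bounded above.
\item If $\mu$ has infinite order, the toric rank is positive. By Lemma \ref{lemma-toric}, we have $\Psi_J\leq\kappa\log|u|+O(1)$.
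\item If $\mu\neq1$ has finite order, then $\mu^e=1$. So $A$, $A_1$, $f$ and $P$ extend over $u=0$. A generator of the inertia group acts on the extension of $A$. On each fiber over $u=0$, it induces an automorphism $\sigma$ which preserves $L$ and fixes $P(0,w)$. It acts on homology by $\mu^{\pm1}$, so $\sigma\neq1$. Let $G=\ker(1-\sigma)$. Then $P_1(0,w)\in f(G)$, and pullback by $f$ embeds $H^0(f(G),L_1^m)$ into $H^0(G,f^*L_1^m)$. By Lemma \ref{lemma-fixed} and Lemma \ref{lemma-no-toric}, we again have $\Psi_J\leq\kappa\log|u|+O(1)$.
\end{itemize}
These estimates hold at every point of $X'$ over a general point of $E$. By (\ref{constants}), we have $\eps\kappa/e\geq2$. Therefore, if $s$ is a local equation of $S_A$, the function $\eps\Psi-\log|s|^2$ is bounded above near a general point of every prime divisor in $X\setminus U$.

Let $\varphi$ be a local plurisubharmonic potential on $X$ of the current $\eps\,\omega_A+mg^2T^2\beta_P$. By (\ref{global-curvature}) and $\eps\leq1$, the function
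\[
\varphi+\eps\Psi-\log|s|^2
\]
is plurisubharmonic on $U$. By the upper bound, it extends across the general points of the boundary divisors. It then extends across the remaining analytic set, which has codimension at least two. Two such local functions differ by a pluriharmonic function. Applying $dd^c$, we obtain a closed positive current on $X$ in the class $\eps\,h(A)+mg^2T^2\hat h_L(P)-S_A$.
\end{proof}

\subsection{Polarizations with unbounded degree}
We use Zarhin's trick \cite{Zarhin} in the following form. The abelian variety
\[
A'=A^4\times(A^\vee)^4
\]
has a principal polarization $L'$ over $K$ whose restriction to the first factor $A$ is $L$.

We recall the construction in order to check the last assertion. Let $\lambda:A^4\to(A^\vee)^4$ be the product polarization, and let $k\geq1$ be an integer that kills its kernel. By the four-square theorem, there is an integral $4\times4$ matrix $\gamma$ with $\gamma^t\gamma=(k-1)\on{Id}$. The kernel of the isogeny
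\[
A^4\times A^4\to A',\qquad(x_1,x_2)\mapsto(x_1-\gamma x_2,\lambda x_2)
\]
is maximal isotropic for $\lambda\times\lambda$. So $\lambda\times\lambda$ descends to a principal polarization $L'$. The isogeny is the identity on $A^4\times0$, which gives the assertion.

We regard $P$ as a point of the first factor of $A'$. It need not be generic in $A'$, but a bounded multiple of it is generic in an abelian subvariety of bounded degree.

\begin{lemma}\label{lemma-subvariety}
For $g\geq1$ and $0<\eps\leq1$, there is an integer $N_1=N_1(g,\eps)$ with the following property. For every $(A,L,P)$, there are an abelian subvariety $B\subset A'$ and an integer $1\leq j\leq N_1$ such that $jP\in B(K)$ and one of the following holds:
\begin{itemize}
\item $B=0$;
\item $B\neq0$, the integer $d=\chi(L'|_B)$ is at most $N_1$, and $jP$ is $T(\dim B,d,\eps)$-generic in $(B,L'|_B)$.
\end{itemize}
\end{lemma}

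\begin{proof}
We start with $B=A'$ and $j=1$. Suppose that $B\neq0$ and that $jP\in B(K)$ is not $T$-generic, where $T=T(\dim B,\chi(L'|_B),\eps)$. Then there are an integer $1\leq i\leq T$ and a proper abelian subvariety $B_0\subset B_{\bar K}$ of degree at most $T$ with $ijP\in B_0$.

Let $Z$ be the intersection of the Galois conjugates of $B_0$. It is an algebraic subgroup of $B$ defined over $K$, and it contains $ijP$. In the projective embedding of $A'_{\bar K}$ given by $3L'$, each conjugate of $B_0$ has degree at most $k=3^{8g}T$. So it is cut out, as a set, by hypersurfaces of degree $k$. By Lemma \ref{lemma-bezout}, both the number of geometric components of $Z$ and the $L'$-degree of its identity component $Z^0$ are at most $(8g)!\,(3k)^{8g}$.

We replace $B$ by $Z^0$, and we replace $j$ by $ij$ times the number of components of $Z$. The new values of $j$ and $\chi(L'|_B)$ are bounded in terms of $g$, $\eps$ and the old values. The dimension of $B$ has dropped, so the process stops after at most $8g$ steps.
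\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-conductor}]
We may assume that $\eps\leq1$. Let $N=N_1(g,\eps/8)$, and let $B$ and $j$ be given by Lemma \ref{lemma-subvariety} for $\eps/8$. The image of $B$ under the first projection $A'\to A$ is an abelian subvariety containing $jP$. Since $P$ is $N$-free, this image is $A$. In particular, $B\neq0$.

As $A$ is a quotient of $B$, we have $S_A\leq S_B$. Since $A'$ is isogenous both to $A^8$ and to $B\times(A'/B)$, we have $h(B)\leq8h(A)$. Since $L'|_A=L$, the height of $jP$ in $(B,L'|_B)$ is $j^2\hat h_L(P)$. Proposition \ref{prop-bounded} for $(B,L'|_B,jP)$ now gives
\[
S_A\leq S_B\leq\frac\eps8\,h(B)+C'j^2\,\hat h_L(P)\leq\eps\,h(A)+C'N^2\,\hat h_L(P).
\]
The constant $C'$ is bounded in terms of $g$ and $\eps$, because $\dim B\leq8g$ and $\chi(L'|_B)\leq N$.
\end{proof}

\section{The canonical class of the base}\label{sec:canonical}

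\subsection{The Arakelov inequality}
For curves, the following inequality is due to Deligne \cite{Deligne}. In higher dimensions, it follows from well-known curvature properties of period maps; compare \cite{Zuo} and \cite{Bru1}. We give the argument because we need the precise coefficient.

\begin{lemma}\label{lemma-arakelov}
If $A$ has maximal variation or $X$ is not uniruled, then
\[
\frac2g\,h(A)\leq K_X+S_A.
\]
\end{lemma}

\begin{proof}
If $X$ is not uniruled, then $K_X$ is pseudo-effective by \cite{BDPP}. Let $k$ be the generic rank of the period map. If $k=0$, then $h(A)=0$ and $X$ is not uniruled, so the lemma holds. Assume that $k\geq1$.

We first consider a $k$-dimensional complex submanifold $Z\subset\mathbb H_g$, with the metric induced by $\omega=-dd^c\log\det Y$. We claim that the curvature form of $K_Z$ is at least $\frac2g\omega$. By homogeneity, we may work at $\tau=i\on{Id}$, where tangent vectors are symmetric matrices. We scale them so that $\omega$ is given by $\on{tr}(\xi\bar\xi)$. The curvature of $\mathbb H_g$ in the direction $\xi$, evaluated on a unit vector $\eta$, is then $-2\on{tr}(\xi\bar\xi\eta\bar\eta)\leq0$. Curvature decreases in submanifolds. We sum over an orthonormal basis of $T_Z$ containing a multiple of $\xi$, and keep only the term of that basis vector. The curvature of $K_Z$ in the direction $\xi$ is therefore at least
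\[
\frac{2\on{tr}\big((\xi\bar\xi)^2\big)}{\on{tr}(\xi\bar\xi)}\geq\frac2g\on{tr}(\xi\bar\xi).
\]
This proves the claim.

Let $\mathcal F\subset\Omega^1_X$ be the saturated subsheaf of rank $k$ that is generically spanned by pullbacks of forms under the moduli map. Its determinant $\mathcal N$ is a line bundle, and it is a subbundle of $\Omega^k_X$ outside a subset of codimension at least two. We shrink $U$ so that the period map has constant rank. For a local generator $\vartheta$ of $\mathcal N$, write
\[
\omega_A^k=\phi\cdot i^{k^2}\vartheta\wedge\bar\vartheta
\]
on $U$. By the claim, $dd^c\log\phi\geq\frac2g\omega_A$.

Consider a general point of a prime divisor $\{t=0\}$ in $X\setminus U$. By the Schwarz lemma, $\omega_A$ is bounded by a multiple of the Poincar\'e metric of the punctured polydisc. Hence $\phi=O(|t|^{-2})$. If the local monodromy is trivial, the period map extends and $\phi=O(1)$.

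Let $s$ be a local equation of $S_A$. As in the proof of Proposition \ref{prop-bounded}, the functions $\log\phi+\log|s|^2$ extend to local plurisubharmonic functions on $X$. They define a closed positive current in the class $\mathcal N+S_A$ which is at least $\frac2g\omega_A$ on $U$. Thus
\[
\frac2g\,h(A)\leq\mathcal N+S_A.
\]

If $k=n$, then $\mathcal N=K_X$. Otherwise $K_X$ is pseudo-effective. In that case, by Campana and P\u aun \cite{CP}, every torsion-free quotient of $\Omega^1_X$ has pseudo-effective determinant. Applying this to $\Omega^1_X/\mathcal F$, we obtain $\mathcal N\leq K_X$.
\end{proof}

\subsection{Heights}

\begin{proof}[Proof of Theorem \ref{thm-height}]
Let $N$ and $C$ be the constants of Theorem \ref{thm-conductor}. Together with Lemma \ref{lemma-arakelov}, that theorem gives
\[
\frac2g\,h(A)\leq K_X+S_A\leq K_X+\eps\,h(A)+C\,\hat h_L(P).\qedhere
\]
\end{proof}

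\begin{example}\label{example-modular}
Let $p\geq5$ be a prime and let $X=X_1(p)$. Let $A$ be the universal elliptic curve, and let $P$ be its point of order $p$. Then $P$ is $(p-1)$-free and $\hat h_L(P)=0$. We have
\[
\deg h(A)=\frac{p^2-1}{24},\qquad\deg S_A=p-1,\qquad\deg K_X=2\deg h(A)-\deg S_A.
\]
Hence
\[
\deg K_X=\left(2-\frac{24}{p+1}\right)\deg h(A).
\]
So for $g=1$, Theorem \ref{thm-height} fails with $\eps=0$, whatever the values of $N$ and $C$.
\end{example}

\subsection{Torsion points}

\begin{proof}[Proof of Theorem \ref{thm-torsion}]
Let $\eps=1/(8g)$ and $N(g)=N_1(g,\eps)$. Let $P$ be a torsion point of order greater than $N(g)$. Choose any polarization $L$, and let $B$ and $j$ be given by Lemma \ref{lemma-subvariety}. Since $jP\neq0$, we have $B\neq0$. Put $b=\dim B$ and $d=\chi(L'|_B)$. The point $jP$ is $T$-generic in $B$, where $T=T(b,d,\eps)$.

We have $T\geq b!\,4^bd$. By Lemma \ref{lemma-fixed}, a point fixed by a nontrivial automorphism of $(B,L'|_B)$ is not $T$-generic. Hence the triple $(B,L'|_B,jP)$ has no nontrivial automorphism over $\bar K$.

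Polarized abelian varieties of given dimension and degree, together with a point of given order, form a separated Deligne--Mumford stack of finite type over $\C$. The objects without nontrivial automorphisms form an open substack, which is a fine moduli space. Let $W$ be a smooth projective model of the closure of the image of $\on{Spec}K$ in this space. Then $X$ dominates $W$, and $(B,L'|_B,jP)$ is the base change of a triple $(B_W,L_W,P_W)$ over $\C(W)$. The point $P_W$ is torsion and $T$-generic. Forgetting the torsion point is a finite map, so the period map of $B_W$ has generic rank $\dim W$.

Suppose that $A$ is traceless. Then so is $B$, because $A'$ is isogenous to $A^8$. Hence $\dim W>0$. We apply Lemma \ref{lemma-arakelov} and Proposition \ref{prop-bounded} on $W$. Since $\eps\leq1/b$, we obtain
\[
K_W\geq\frac2b\,h(B_W)-S_{B_W}\geq\frac1b\,h(B_W).
\]
So $c_1(K_W)$ contains a closed positive current $\Theta\geq\frac1b\omega_{B_W}$. By Boucksom \cite{Boucksom}, the volume of a line bundle is at least the integral of the top power of the absolutely continuous part of any closed positive current in its class. The form $\omega_{B_W}$ is strictly positive on a dense open set. Hence $\on{vol}(W)>0$, which proves (1).

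Under the hypothesis of (2), $A$ is traceless. Moreover, $B$ is isogenous to a nonempty product of simple abelian subvarieties of $A$, so it has maximal variation. Thus $\dim W=\dim X$, and $X$ is generically finite over a variety of general type. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-volume}]
Every finite subgroup of $A(K)$ is generated by $2g$ elements. So it is enough to bound the order of a torsion point. By Theorem \ref{thm-torsion}(2), we may assume that $X$ is of general type. Since $A$ has maximal variation, $n\leq g(g+1)/2$.

By Hacon--McKernan, Takayama and Tsuji \cite{HM}, \cite{Takayama}, \cite{Tsuji}, there is an integer $r_n$, depending only on $n$, such that $|r_nK_X|$ defines a birational map onto its image. The image has degree at most $r_n^nV$. A general linear projection presents $K$ as an extension of $K_0=\C(\mathbb P^n)$ of degree at most $r_n^nV$.

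Let $A_0$ be the Weil restriction of $A$ from $K$ to $K_0$. It has dimension at most $g\,r_n^nV$, and $A_0(K_0)=A(K)$. It is traceless, because a homomorphism from a constant abelian variety to $A_0$ is the same as one to $A$. Projective space dominates no variety of general type of positive dimension. By Theorem \ref{thm-torsion}(1), every torsion point of $A_0(K_0)$ has order at most $N(\dim A_0)$. This is bounded in terms of $g$ and $V$.
\end{proof}

The last example shows why the hypotheses on the variation are needed.

\begin{example}\label{example-product}
Let $X=\mathbb P^1\times X_1(p)$ for a prime $p\geq5$. Let $A_1$ be the pullback of a non-isotrivial elliptic curve from the first factor. Let $(A_2,P)$ be the pullback of the universal pair from the second factor.

The variety $X$ is uniruled, and $A_2$ does not have maximal variation. On a curve $\mathbb P^1\times\{x\}$, the classes $h(A_2)$ and $\hat h_L(P)$ have degree $0$, while $K_X$ has degree $-2$. So the conclusion of Theorem \ref{thm-height} fails for $A_2$.

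The product $A=A_1\times A_2$ is traceless and has maximal variation. It has a point of order $p$, although $\on{vol}(X)=0$. So in Theorem \ref{thm-torsion}(2) and Theorem \ref{thm-volume}, maximal variation of $A$ alone is not enough. The conclusion of Theorem \ref{thm-torsion}(1) does hold for large $p$, through the projection to $X_1(p)$.
\end{example}

\end{document}
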